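\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\def\kk{\Bbbk}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\CC{\mathcal C}
\def\N{\mathcal N}
\def\SS{\mathcal S}
\def\T{\mathcal T}
\def\e{\mathsf e}
\def\f{\mathsf f}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{Quantum link invariants are $q$--holonomic\\ for all groups and in all 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
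\maketitle

\begin{abstract}
Garoufalidis and L\^e showed that the quantum invariant of a knot in $S^3$, viewed as a function of the color, is $q$--holonomic for every simple Lie algebra but $G_2$. We prove this for every reductive group, every link in every closed oriented 3--manifold, and every $q$ that is not a root of unity. The holonomic rank is at most exponential in the number of tetrahedra or of crossings, and exponential growth does occur. The same dimension count shows that the skein module of a compact 3--manifold has finite length over the skein algebra of its boundary, and settles two conjectures of Jordan and Romaidis.
\end{abstract}

\section{Introduction}

\subsection{Jones meets Heegaard}

Let $G$ be a connected reductive complex group of dimension $d$ and rank $r$, with weight lattice $\Lambda$, dominant weights $\Lambda_+$, Weyl group $W$ and half-sum of positive roots $\rho$. Let $\kk$ be a field of characteristic zero. Throughout the paper, $q\in\kk^\times$ is \emph{not a root of unity}; it may be an indeterminate or a number. Our 3--manifolds are compact, connected and oriented.

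Let $L$ be a framed oriented link with $n$ components in a closed 3--manifold $M$. Coloring the components by simple modules of the quantum group of $G$ gives the \emph{colored Jones function}
$$
J_L\colon \Lambda_+^n\longrightarrow \Sk(M),
$$
with values in the $G$--skein module of $M$. For $M=S^3$ the target is $\kk$, and $J_L$ is the Reshetikhin--Turaev invariant. We extend $J_L$ to $\Lambda^n$ by asking that it be multiplied by $\sgn(w)$ when one color $\lambda$ is replaced by $w(\lambda+\rho)-\rho$. For example, the function of the $0$--framed Hopf link is
\begin{equation}\label{eq.hopf}
\frac{H(\lambda,\mu)}{H(0,0)},\qquad\text{where}\quad H(\lambda,\mu)=\sum_{w\in W}\sgn(w)\,q^{(\lambda+\rho,\,w(\mu+\rho))}.
\end{equation}
Each of its $|W|$ terms satisfies a first order recursion in every direction. To describe what survives of this for other links, let $\mu,\nu\in\Lambda^n$ act on vector-valued functions on $\Lambda^n$ by
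$$
(Q^\mu f)(\lambda)=q^{\sum_i(\mu_i,\lambda_i+\rho)}f(\lambda),\qquad (E^\nu f)(\lambda)=f(\lambda+\nu).
$$
These operators generate a $q$--torus algebra $\T$. Let $\T_k$ be the span of the $Q^\mu E^\nu$ with $|\mu_i|,|\nu_i|\le k$ for all $i$. Its dimension grows like $k^{2rn}$, and $f$ is called \emph{$q$--holonomic} if
$$
\dim_\kk \T_kf=O(k^{rn}).
$$
The \emph{holonomic rank} $\rk f$ is the dimension of $\kk(Q)\otimes_{\kk[Q^{\pm1}]}\T f$ over the field $\kk(Q)$ of rational functions in the $Q$'s. For each $\nu$ there is a nontrivial recursion $\sum_{j=0}^{\rk f}p_j(Q)E^{j\nu}f=0$. When $r=n=1$, the rank is the least order of a recursion for $f$.

Our main result is the following.

\begin{theorem}\label{thm.1}
For every $G$, every $q$ that is not a root of unity, and every framed oriented link $L$ in a closed 3--manifold, the function $J_L$ is $q$--holonomic.
\end{theorem}

The proof gives a bound of the optimal order of growth. Say that $(M,L)$ has \emph{size} $t$ if the exterior of $L$ has a simplicial triangulation with $t$ tetrahedra in which the meridian and the framing longitude of each component are simple closed edge paths. Every pair has some size.

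\begin{theorem}\label{thm.2}
There is a constant $C$, depending only on $G$ and the inner product on $\Lambda$, with the following properties.

{\rm(a)} If $(M,L)$ has size $t$, then $\dim\T_kJ_L\le C^t\,k^{rn}$ for all integers $k\ge1$, and $\rk J_L\le C^t$.

{\rm(b)} If $L\subset S^3$ has a connected diagram with $c\ge1$ crossings, then $\rk J_L\le C^c$.

{\rm(c)} For every $G$ and every even $c\geq2$, some such link has $\rk J_L\ge|W|^{c/2}$. For $G=SL_2$ and $q$ an indeterminate, there are $\delta>0$ and infinitely many \emph{knots} $K$ with $\rk J_K\ge(1+\delta)^{c(K)}$, where $c(K)$ is the crossing number.
\end{theorem}

Behind both theorems lies an estimate for skein modules, which has a second consequence. For a 3--manifold $X$, let $h$ be the sum of the genera of its boundary components. Let $\SS(X)$ be the internal skein module of $X$ with one gate on each boundary component, and let $\A$ be the internal skein algebra of the boundary. Definitions are recalled in Section~\ref{sec.gates}. The Gelfand--Kirillov dimension of $\A$ is $2dh$. For a torus, $\A$ is the algebra $\mathcal D_q(G)$ of $q$--difference operators on $G$.

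\begin{theorem}\label{thm.3}
Let $G$ be arbitrary, and let $q$ not be a root of unity.

{\rm(a)} Every nonzero equivariant $\A$--module has Gelfand--Kirillov dimension at least $dh$.

{\rm(b)} $\SS(X)$ is a finitely generated $\A$--module. If it is nonzero, its Gelfand--Kirillov dimension is $dh$.

{\rm(c)} $\Sk(X)$ has finite length over the skein algebra of $\partial X$. If $X$ is closed and has a simplicial triangulation with $t$ tetrahedra, then $\dim\Sk(X)\le C^t$.
\end{theorem}

We close this subsection with three remarks.

\begin{remark}
Jordan and Romaidis \cite[Conjectures 1 and 2]{JR} conjectured finite generation, holonomicity and Bernstein's inequality at all $q$ that are not roots of unity, for $G=\mathbb C^\times,SL_2,GL_2$. They also raised the problem of passing to other groups. Theorem~\ref{thm.3} proves these statements for all $G$, with holonomicity measured by Gelfand--Kirillov dimension.
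\end{remark}

\begin{remark}
For $\mathfrak{sl}_2$ and knots in $S^3$, an exponential bound on the order is stated in \cite[Theorem 2]{GL}. It is deduced there from an estimate of Wilf and Zeilberger of the form $(4STB^2)^s/s!$. The parameters $S,T,s$ all grow linearly with $c$, so that estimate is itself at least $c^c$. Theorem~\ref{thm.2}(b) does not use it.
\end{remark}

\begin{remark}
We do not determine the best base $C$, and we do not bound the degree in $q$ of the recursions. Our bounds depend on $G$, so they do not give recursions for $SL_N$ that are uniform in $N$, as in \cite{GLL}.
\end{remark}

\subsection{Earlier notions and results}

Garoufalidis and L\^e \cite{GL} proved Theorem~\ref{thm.1} for $M=S^3$ and $q$ an indeterminate: for links when the Lie algebra is $\mathfrak{sl}_2$, and for knots when it is simple and not $G_2$. Their proof rests on $q$--hypergeometric state sums. To our knowledge the case of $G_2$ has remained open. The colored HOMFLYPT polynomial was treated in \cite{GLL}. Belletti \cite[Theorem 3.8]{Be1} extended the $SL_2$ theorem to links in closed 3--manifolds. The link between recursions and skeins on the boundary torus is due to Frohman, Gelca and Lofaro \cite{FGL}; see \cite{Si} for higher rank.

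Finiteness of skein modules of closed manifolds, for all $G$ and generic $q$, is the subject of \cite{GJS}. For manifolds with boundary and generic $q$, Jordan and Romaidis \cite{JR} proved finite generation and holonomicity for the three groups above. Belletti and Detcherry \cite{BD} proved a localized finiteness theorem for $SL_2$.

The work closest to ours is Belletti's recent paper \cite{Be2}. For $SL_2$ and every $q$ that is not a root of unity, he bounds the dimension of the skein module of a closed manifold by $B^{3g-3}$, where $g\ge2$ is the genus of a Heegaard splitting and $B$ is a total intersection number. A similar bound holds for localized skein modules, and hence for the order of a recursion. He also announces finiteness in higher rank, which will overlap with the closed case of Theorem~\ref{thm.3}(c). The idea of using ``vacuum operators'' to produce many independent vectors in a handlebody appears in that paper, and Lemma~\ref{lem.cut} and Proposition~\ref{prop.handles} below are a version of it with gates. The proof of Theorem~\ref{thm.3}(a) follows the pattern of Joseph's proof of Bernstein's inequality for the Weyl algebra; see \cite[Chapter 9]{Cou}.

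\subsection{Plan of the proof}

Section~\ref{sec.prelim} contains three algebraic lemmas. Section~\ref{sec.gates} recalls skein modules with gates.

In Section~\ref{sec.growth} we show that each 2--handle lowers the degree of growth of such a module by $d$. For the exterior of an $n$--component link, this leaves growth $k^{dn}$.

In Section~\ref{sec.link} we lower the exponent from $dn$ to $rn$. Open meridians supply the missing $d-r$ dimensions for each component, provided that its color is far from the walls of the Weyl chamber. A random translation moves enough colors away from the walls. Theorems~\ref{thm.1} and~\ref{thm.2}(a) follow.

Section~\ref{sec.complexity} completes the proof of Theorem~\ref{thm.2}, and Section~\ref{sec.bernstein} proves Theorem~\ref{thm.3}.

The letters $C,C',C_1$ denote constants that depend only on $G$ and the inner product. The first two may change from line to line.

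\section{Quantum groups and $q$--holonomic functions}\label{sec.prelim}

\subsection{Preliminaries}

Fix a $W$--invariant positive definite rational inner product on $\Lambda$, with $(\alpha,\alpha)\in2\BZ$ for all roots $\alpha$. Fix an integer $D>0$ such that $D(\cdot,\cdot)$ is integral on $\Lambda+\BZ\rho$. We assume that a root $q^{1/2D}\in\kk$ has been chosen, and put $v=q^{1/2}$. The quantum group $U$ has generators $\e_i,\f_i$ for the simple roots $\alpha_i$, and $K_\mu$ for $\mu\in\Lambda$. Let $\CC$ be the category of its finite-dimensional modules of type 1.

Write $z^\mu$ for the monomials of $\kk[\Lambda]$, and $\chi(q^y)$ for the value of $\chi\in\kk[\Lambda]$ at $z^\mu=q^{(\mu,y)}$. We use the following standard facts \cite{APW,Ja,Tu}.

\medskip\noindent{\bf Fact 0}
\begin{itemize}
\item $\CC$ is a semisimple ribbon category. Its simple objects $V_\lambda$, $\lambda\in\Lambda_+$, are absolutely simple. They have the classical characters and nonzero quantum dimensions.
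\item The subalgebras $U^\pm$ have the classical graded dimensions, and $V_\lambda\cong U^-/\sum_iU^-\f_i^{\la\lambda,\alpha_i^\vee\ra+1}$.
\item The $R$--matrix is $\Theta\kappa$. Here $\kappa$ multiplies a tensor of vectors of weights $\mu,\nu$ by $v^{(\mu,\nu)}$, and $\Theta=1+\sum_ic_i\,\e_i\otimes\f_i+\cdots$ with $c_i\neq0$. The omitted terms lie in $U^+_\beta\otimes U^-_{-\beta}$ with $\beta$ of height at least two.
\item A suitably oriented meridian colored by $\chi\in\kk[\Lambda]^W$ acts on a strand colored by $V_\lambda$ as the scalar $\chi(q^{\lambda+\rho})$.
\end{itemize}

Let $\CC_k$ consist of the modules whose weights have norm at most $k$. This class is closed under duals and summands, and $\CC_k\otimes\CC_l\subset\CC_{k+l}$. Let $R_k\subset\kk[\Lambda]^W$ be the span of the characters of these modules. It consists of the invariants whose monomials have norm at most $k$. Put
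$$
O_k=\bigoplus_{\lambda\in\Lambda_+,\ |\lambda|\le k}(V_\lambda\otimes V_\lambda^*)^*.
$$
Weyl's dimension formula gives
\begin{equation}\label{eq.Ok}
C^{-1}k^d\le\dim O_k\le Ck^d\qquad(k\ge1).
\end{equation}
Finally, the weights far from the walls form the set
$$
\Omega_k=\{\lambda\in\Lambda: |\la\lambda+\rho,\alpha^\vee\ra|>k\text{ for all roots }\alpha\}.
$$

\begin{remark}
For $G$ simple and simply connected, our definition of $q$--holonomicity implies that of \cite{GL}. The latter uses functions on $\Lambda_+^n$ and the multiplication operators $q^{\la\lambda,\alpha_i^\vee\ra}$. Restricting functions can only lower dimensions. The coroot lattice is commensurable with $\Lambda$, so a monomial of degree $k$ in the operators of \cite{GL} is one of finitely many multiplication operators times an element of $\T_{O(k)}$.
\end{remark}

\subsection{A projector of linear degree}

\begin{lemma}\label{lem.proj}
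For $k\ge1$ there is $P_k\in R_{Ck}$ such that $P_k(q^{\lambda+\rho})=\delta_{\lambda,0}$ for all $\lambda\in\Lambda_+$ with $|\lambda|\le k$.
\end{lemma}

\begin{proof}
Fix a basis $\epsilon_1,\dots,\epsilon_r$ of $\Lambda$. If $0\neq\nu\in\Lambda$ and $|\nu|\le k+2|\rho|$, then some $D(\epsilon_i,\nu)$ is a nonzero integer of absolute value at most $C'k$. Hence
$$
p=\prod_{i=1}^r\ \prod_{0<|j|\le C'k}\frac{q^{-(\epsilon_i,\rho)}z^{\epsilon_i}-q^{j/D}}{1-q^{j/D}}
$$
vanishes at $q^{\rho+\nu}$ for such $\nu$, and equals $1$ at $q^\rho$. Put $P_k=\sum_{w\in W}w(p)$. The weight $w(\lambda+\rho)-\rho$ has norm at most $k+2|\rho|$, and it is zero only when $\lambda=0$ and $w=1$.
\end{proof}

\subsection{Independent operators on a large module}

Given $y\in V_{2\rho}$ and $\xi\in V_{2\rho}^*$, the double braiding $R_{21}R$ of $V_{2\rho}\otimes V$ defines an operator $(\xi\otimes\id)R_{21}R(y\otimes\id)$ on every $V\in\CC$. We call linear combinations of these \emph{clasp operators}.

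\begin{lemma}\label{lem.clasp}
For each integer $k\ge1$ there is a family of at least $C^{-1}k^{d-r}$ products, each of at most $2k$ clasp operators, that is linearly independent on $V_\lambda$ for every $\lambda\in\Lambda_+\cap\Omega_k$.
\end{lemma}

\begin{proof}
Let $y_0$ be a highest weight vector of $V_{2\rho}$; note that $\f_iy_0\ne0$. By Fact 0, the coefficient of $R_{21}R$ from $y_0$ to $\f_iy_0$ is a nonzero multiple of $\e_iK_{4\rho}$. The coefficient from $\f_iy_0$ to $y_0$ is a nonzero multiple of $\f_iK_{4\rho-\alpha_i}$.

Choose bases $\{\f_I\}$ and $\{\e_J\}$, consisting of words in the generators, of the parts of $U^-$ and $U^+$ of height at most $k$. There are $(d-r)/2$ positive roots, so each basis has at least $C^{-1}k^{(d-r)/2}$ elements. For every pair $I,J$, some operator $\f_I\e_JK_{\nu(I,J)}$ is a product of at most $2k$ clasp operators. We claim that these operators are independent on $V_\lambda$.

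Let $y_\lambda$ be a highest weight vector. Since $\la\lambda,\alpha_i^\vee\ra\ge k$ for all $i$, the vectors $\f_Iy_\lambda$ are independent. For $\beta$ of height at most $k$, consider the pairing $U^+_\beta\times V_\lambda[\lambda-\beta]\to\kk y_\lambda$. It has no kernel on the right because $V_\lambda$ is simple. The two spaces have equal dimensions, so the pairing is perfect.

Suppose that $\sum c_{IJ}\f_I\e_JK_{\nu(I,J)}=0$ is a nontrivial relation. Among the weights of the $\e_J$ that occur, choose $\beta$ of least height, and restrict the relation to $V_\lambda[\lambda-\beta]$. The $K$'s act by nonzero scalars, and each occurring $\e_J$ of weight other than $\beta$ acts by zero. The remaining operators are the products of the independent vectors $\f_Iy_\lambda$ with the independent functionals defined by the $\e_J$ of weight $\beta$. So their coefficients vanish, a contradiction.
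\end{proof}

\subsection{Invariant operators and distant colors suffice}

Let $\B_k\subset\T$ be the span of the products $\prod_{i=1}^n\chi_i'(E)\chi_i(Q)$, where $\chi_i,\chi_i'\in R_k$ and the $i$th factor acts on the $i$th variable.

\begin{lemma}\label{lem.walls}
For every vector-valued function $f$ on $\Lambda^n$ and every integer $k\ge1$,
$$
\dim\T_kf\le C^n\dim\big(\B_{Ck}f\big)\big|_{\Omega_k^n}.
$$
\end{lemma}

\begin{proof}
Choose a finite set $S\subset\Lambda$ containing $0$ such that the monomials $z^\sigma$, $\sigma\in S$, generate $\BQ[\Lambda]$ as a module over its $W$--invariants. Express the products $z^{\pm\epsilon_i}z^\sigma$ in these generators. Induction on word length then gives $z^\mu\in\sum_{\sigma\in S}z^\sigma R_{C|\mu|}$. Monomials in $E$ and $Q$ commute up to scalars. So for $n=1$ and $|\mu|,|\nu|\le l$,
$$
E^\nu Q^\mu\in\sum_\sigma Q^\sigma E^\nu R_{Cl}(Q)\subset\sum_{\sigma,\tau}Q^\sigma E^\tau R_{Cl}(E)R_{Cl}(Q).
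$$
For general $n$ this gives $\T_l\subset\sum_{\sigma,\tau\in S^n}Q^\sigma E^\tau\B_{Cl}$. Choose $k'\le Ck$ with $\Omega_{k'}+S\subset\Omega_k$. Then
\begin{equation}\label{eq.inv}
\dim(\T_lf)|_{\Omega_{k'}^n}\le|S|^{2n}\dim(\B_{Cl}f)|_{\Omega_k^n}.
\end{equation}

Now let $N=\dim\T_kf$. Choose points $\lambda^1,\dots,\lambda^N\in\Lambda^n$ and linear forms $\xi_j$ on the target of $f$ such that the functionals $g\mapsto\xi_j(g(\lambda^j))$ are independent on $\T_kf$. The complement of $\Omega_{k'}$ in $\Lambda$ is a union of $(d-r)/2$ slabs of width $O(k)$. So there is $C_1$ such that, for any $\lambda\in\Lambda$, at least half of the $\nu\in\Lambda$ with $|\nu|\le C_1k$ satisfy $\lambda-\nu\in\Omega_{k'}$.

By averaging, there is $\nu\in\Lambda^n$ with all $|\nu_i|\le C_1k$ such that at least $2^{-n}N$ of the points $\lambda^j-\nu$ lie in $\Omega_{k'}^n$. Since $(E^\nu g)(\lambda^j-\nu)=g(\lambda^j)$, the restriction of $E^\nu\T_kf$ to $\Omega_{k'}^n$ has dimension at least $2^{-n}N$. Apply \eqref{eq.inv} with $l=(1+C_1)k$.
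\end{proof}

\section{Skein modules with gates}\label{sec.gates}

\subsection{Stated graphs}

The skein module $\Sk(X)$ is spanned by isotopy classes of closed $\CC$--colored ribbon graphs in $X$, modulo the Reshetikhin--Turaev relations in balls.

A \emph{gate} is an oriented interval in $\partial X$. Suppose that $X$ has $b$ disjoint gates. A \emph{stated graph} is a colored ribbon graph whose free ends lie along the gates, together with a \emph{state}. A state is a linear functional on the tensor product of the modules at the ends, taken in order along the gates. The \emph{internal skein module} $\SS(X)$ is spanned by stated graphs, linearly in the state, modulo isotopy, the relations in balls, and one more relation: a coupon next to a gate may be \emph{absorbed}, by composing the state with its morphism.

Let $\Sigma$ be the surface obtained from $\partial X$ by removing an open disk at each gate, the gate being a radius of that disk. The gate ends at a base point on $\partial\Sigma$. Put vertical gates on $\Sigma\times[0,1]$ over the base points, and let $\A=\SS(\Sigma\times[0,1])$. The following properties are standard \cite{GJS,Ha,JR}.

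\medskip\noindent{\bf Fact 1}
\begin{itemize}
\item $\SS(X)=\bigoplus_V\Sk(X;V)\otimes V^*$. Here $V$ runs over the $b$--tuples of simple modules, and $\Sk(X;V)$ is the skein module with one end at each gate, colored as prescribed by $V$. Thus $\SS(X)$ is a semisimple $U^{\otimes b}$--module with invariant part $\Sk(X)$. We write $\av$ for the projection onto invariants.
\item Stacking makes $\A$ an algebra. Gluing $\Sigma\times[0,1]$ to $X$ as a collar makes $\SS(X)$ an $\A$--module. In a product, left factors lie further out and their states are tensored with the others.
\item $\SS(X)$ is \emph{equivariant}: it is a sum of simple modules from $\CC^{\boxtimes b}$, and the action of $\A$ is a morphism of $U^{\otimes b}$--modules.
\item Attaching 2--handles away from the gates induces a surjection of internal skein modules. Removing an open ball changes nothing. If a gate is put on the new sphere, the old module is the part invariant at that gate.
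\end{itemize}

A simple closed curve $\beta\subset\Sigma$ colored by a virtual character $\chi$ gives an element $\beta(\chi)\in\A$. An arc $\gamma\subset\Sigma$ between base points, colored by $V_\lambda$ and given a state $a$, gives $\gamma(a)\in\A$. If both ends lie on one gate, we fix an order for them. We extend $a\mapsto\gamma(a)$ linearly to $O_k$.

\subsection{Handlebodies}

Let $H$ be a handlebody with gates. Let $\Delta_1,\dots,\Delta_p$ be disjoint disks that cut $H$ into balls with exactly one gate each. For $\mathbf k=(k_1,\dots,k_p)$, let $F_{\mathbf k}(H)\subset\SS(H)$ be spanned by the stated graphs such that, for each $i$, the tensor product of the modules crossing $\Delta_i$ lies in $\CC_{k_i}$. These spaces are $U^{\otimes b}$--stable and exhaust $\SS(H)$. A curve or arc in $\partial H$ that is colored in $\CC_l$ and meets $\partial\Delta_i$ in $j$ points raises $k_i$ by at most $jl$.

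\begin{lemma}\label{lem.handlebody}
$\dim F_{\mathbf k}(H)\le\prod_i\dim O_{k_i}$.
\end{lemma}

\begin{proof}
Decompose the tensor product crossing each $\Delta_i$ into simple summands. The part of the graph in each ball is then a morphism from the modules entering that ball to the modules at its gate, and we absorb it. What remains is a fixed system of arcs, one through each $\Delta_i$, with a state in $O_{k_1}\otimes\dots\otimes O_{k_p}$.
\end{proof}

\subsection{Cutting a pair of arcs}

For an arc $\gamma$ as above, let $\bar\gamma$ be its mirror image under the reflection of $[0,1]$, with the opposite orientation.

\begin{lemma}\label{lem.cut}
{\rm(a)} Suppose that the tensor product of the strands of a graph that cross a disk $\Delta$ lies in $\CC_k$. Adding $\partial\Delta$, colored by $P_k$, has the same effect as inserting on these strands the projection onto invariants.

{\rm(b)} Let $a,a'\in O_k$. In $\bar\gamma(a')\gamma(a)$, insert the projection onto invariants on the two strands lying over an interior point of $\gamma$. The result is $\la a',a\ra\cdot1\in\A$, where $\la\cdot,\cdot\ra$ is a perfect pairing on $O_k$.
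\end{lemma}

\begin{proof}
Part (a) follows from Fact 0 and Lemma~\ref{lem.proj}, after decomposing the strands into simple summands.

For (b), let $\gamma$ and $\bar\gamma$ be colored by $V_\lambda$ and $V_\mu$. The projection is zero unless $\lambda=\mu$. In that case it replaces the two strands by a cup and a cap, and divides by the quantum dimension. The two resulting arcs retract to the gates along the vertical band between $\gamma$ and $\bar\gamma$. They become trivial arcs, nested if they lie at the same gate, each joining an end of $\gamma$ to the corresponding end of $\bar\gamma$. Absorbing them evaluates $a'\otimes a$ on two coevaluation tensors, and this pairing is perfect.
\end{proof}

\section{The growth of a skein module}\label{sec.growth}

\subsection{Attaching 2--handles}

Keep $H$ and $\Delta_1,\dots,\Delta_p$ as above. Let $Y$ be obtained from $H$ by attaching 2--handles along disjoint curves $\beta_1,\dots,\beta_s$ that avoid the gates, and let $\pi\colon\SS(H)\to\SS(Y)$ be the induced surjection. Suppose that there are arcs $\gamma_1,\dots,\gamma_s$ in $\partial H$, running between gates, such that
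\begin{equation}\label{eq.dual}
\gamma_j\text{ crosses }\beta_j\text{ exactly once, and is disjoint from }\beta_{j'}\text{ for }j'>j.
\end{equation}
Let $\omega_i$ be one plus the total number of points in which the $\beta_j$ and $\gamma_j$ meet $\partial\Delta_i$. Put $F_k(Y)=\pi\big(F_{(k\omega_1,\dots,k\omega_p)}(H)\big)$.

\begin{proposition}\label{prop.handles}
For $k\ge1$ we have $\dim F_k(Y)\le C^{p+s}(\omega_1\cdots\omega_p)^d\,k^{d(p-s)}$.
\end{proposition}

\begin{proof}
For $a=a_1\otimes\dots\otimes a_s$ and $a'=a'_1\otimes\dots\otimes a'_s$ in $O_k^{\otimes s}$, define operators on $\SS(H)$ by
$$
\Phi(a)=\gamma_s(a_s)\beta_s(P_{2k})\cdots\gamma_1(a_1)\beta_1(P_{2k}),\qquad
\bar\Phi(a')=\bar\gamma_1(a_1')\cdots\bar\gamma_s(a_s').
$$
We claim that for all $x\in\SS(H)$,
\begin{equation}\label{eq.decode}
\pi\big(\bar\Phi(a')\Phi(a)x\big)=\prod_j\la a_j',a_j\ra\;\pi(x).
\end{equation}
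In $Y$, the curve $\beta_s$ bounds the disk that runs outward through the collar and is closed off by the core of its 2--handle. This disk misses everything that lies further in than $\beta_s$. By \eqref{eq.dual} it also misses $\bar\gamma_1,\dots,\bar\gamma_{s-1}$. So it is crossed only by $\gamma_s$ and $\bar\gamma_s$, once each. By Lemma~\ref{lem.cut} we may replace $\bar\gamma_s(a_s')\gamma_s(a_s)\beta_s(P_{2k})$ by $\la a_s',a_s\ra$. Repeating this for $s-1,\dots,1$ proves \eqref{eq.decode}.

Choose a subspace $Z\subset F_{(k\omega_i)}(H)$ that $\pi$ maps isomorphically onto $F_k(Y)$. By \eqref{eq.decode}, the map $a\otimes x\mapsto\Phi(a)x$ is injective on $O_k^{\otimes s}\otimes Z$. Since $P_{2k}\in R_{Ck}$, its image lies in $F_{(Ck\omega_i)}(H)$. Lemma~\ref{lem.handlebody} gives
$$
(\dim O_k)^s\,\dim F_k(Y)\le\prod_{i=1}^p\dim O_{Ck\omega_i},
$$
and \eqref{eq.Ok} finishes the proof.
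\end{proof}

\subsection{Triangulated manifolds}

Let $X$ have a simplicial triangulation with $t$ tetrahedra. On each component of $\partial X$ choose a base vertex, and put one gate next to it. Call a curve in $\Sigma$ \emph{short} if it follows a simple closed edge path. Call an arc \emph{short} if it follows such a path from the base vertex back to itself.

\begin{proposition}\label{prop.growth}
$\SS(X)$ is the increasing union of $U^{\otimes b}$--submodules $F_k$, $k\ge1$, with the empty graph in $F_1$, such that the following hold.

{\rm(a)} $\dim F_k\le C^tk^{dh}$.

{\rm(b)} For each arc $\gamma$ in $\Sigma$ there is a number $B$ with $\gamma(O_l)F_k\subset F_{k+Bl}$ for all $k,l$.

{\rm(c)} Consider a product of short curves and arcs. Suppose that on each component of $\partial X$ their colors lie in $\CC_{l_1},\CC_{l_2},\dots$ with $\sum_jl_j\le l$. Then the product maps $F_k$ into $F_{k+2l}$.
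\end{proposition}

\begin{proof}
We use many gates, so that all the arcs $\gamma_j$ can be local. Add a collar to $X$, and let $H$ be a regular neighborhood of the 1--skeleton. Attaching one 2--handle for each triangle gives $X$ with a ball removed from each tetrahedron. The attaching curves cut $\partial H$ into \emph{regions}, one for each tetrahedron and one for each component of $\partial X$. The disks dual to the edges cut each region into \emph{corners}, one for each of its vertices. Put a gate in every corner.

As the $\Delta_i$, take the disks dual to the edges and, for all gates but one at each vertex, a small disk cutting off a ball around that gate.

In each region choose a spanning tree of its vertices and edges. Root it at the base vertex if the region belongs to $\partial X$, and anywhere otherwise. For each non-root gate, take as a curve $\beta_j$ a small circle around it. Take as $\gamma_j$ the arc that runs inside the region, along the tree, from this gate to its parent. List these pairs first, with parents before children. After them list the attaching curves of the triangles. For such a curve, let $\gamma_j$ cross it near one vertex and join the gates of the corners on its two sides. Then \eqref{eq.dual} holds.

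The resulting manifold $Y$ is $X$ with some balls removed, because a 2--handle along a small circle merely splits off a boundary sphere containing the encircled gate. Every component of $\partial Y$ now has exactly one gate. If $b'$ is the number of gates, then
$$
p-s=b'-\chi(H)-s=b'-\chi(Y)=b'-\tfrac12\chi(\partial Y)=h.
$$
We have $p,s=O(t)$, and each $\beta_j$ or $\gamma_j$ meets the disks in at most three points. Hence $\prod\omega_i\le\exp\sum\omega_i\le C^t$. Let $F_k\subset\SS(X)$ be the image of $F_k(Y)$ under averaging at the gates of the new spheres. Proposition~\ref{prop.handles} gives (a).

A curve or arc in $\Sigma$ can be pushed off the 2--handles into $\partial H$, and its action then lifts to $\SS(H)$. Since all $\omega_i\ge1$, this gives (b). A short curve or arc meets each $\partial\Delta_i$ at most twice, and no $\partial\Delta_i$ is met by short curves or arcs from two different components of $\partial X$. This gives (c).
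\end{proof}

\section{The colored Jones function of a link}\label{sec.link}

Let $X$ be the exterior of $L$, triangulated as in the definition of size. Choose the base vertices on the meridians. Then $h=n\le t$.

\subsection{Closed curves on the boundary}

For $x\in\Sk(X)$ and $\lambda\in\Lambda_+^n$, let $J_x(\lambda)\in\Sk(M)$ be the union of $x$ with the link $L$ colored by $\lambda$. Extend $J_x$ to $\Lambda^n$ by the same rule as $J_L=J_\emptyset$.

\begin{lemma}\label{lem.peripheral}
Let $x$ consist of the meridians colored by $\chi_1,\dots,\chi_n$ and, closer to $L$, the framing longitudes colored by $\chi_1',\dots,\chi_n'$. Then $J_x=\prod_i\chi_i'(E)\chi_i(Q)\,J_L$.
\end{lemma}

\begin{proof}
We treat one component at a time. The longitude replaces the color $V_\lambda$ by its tensor product with the virtual module of character $\chi'=\sum_\nu c_\nu z^\nu$. The meridian multiplies each summand $V_\mu$ of this product by $\chi(q^{\mu+\rho})$. The function $\chi(Q)J_L$ obeys the same sign rule as $J_L$. So the Brauer--Klimyk formula turns the sum over the summands into $\sum_\nu c_\nu\,(\chi(Q)J_L)(\lambda+\nu)$. This proves the identity for dominant $\lambda$, and both sides obey the sign rule.
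\end{proof}

\subsection{Open meridians}

Let $m_i$ be the short arc that follows the $i$th meridian. Lemma~\ref{lem.clasp} provides a family of products of clasp operators. We now realize it inside $\A$.

\begin{proposition}\label{prop.open}
For each integer $k\ge1$ there is a family $Z_k$ of at least $(C^{-1}k^{d-r})^n$ elements of $\A$ with the following properties. Each is a product of stated arcs colored by $V_{2\rho}$, with at most $2k$ copies of each $m_i$. If $x_1,\dots,x_N\in\Sk(X)$ and the functions $J_{x_j}$ are linearly independent on $\Omega_k^n$, then the elements $\zeta x_j$, for $\zeta\in Z_k$ and $1\le j\le N$, are linearly independent in $\SS(X)$.
\end{proposition}

\begin{proof}
On the $i$th boundary torus take a closed meridian parallel to $m_i$. Take also an arc $\ell_i$ from the gate to itself that crosses this meridian once, in the direction of $L$, and is disjoint from $m_i$ in its interior. One end of $\ell_i$ lies between the two ends of $m_i$; we order the ends of $\ell_i$ on the gate so that this one comes first. Attaching 2--handles along the closed meridians turns $X$ into $M$ with $n$ balls removed, with one gate on each sphere.

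Fix $\lambda\in\Lambda_+^n$ and color $\ell_i$ by $V_{\lambda_i}$. Let $W_i$ be the module at its first end, which is $V_{\lambda_i}$ or its dual. A state of $\ell_i$ is a functional $\theta_i$ on $W_i\otimes W_i^*=\End(W_i)$. Adding these arcs, attaching the 2--handles and averaging defines a linear map
$$
\Psi_\theta\colon\SS(X)\to\Sk(M),\qquad\Psi_\theta(y)=\av\big(\ell_1(\theta_1)\cdots\ell_n(\theta_n)\,y\big).
$$
If $x\in\Sk(X)$, then the only ends at the $i$th gate are those of $\ell_i$. Averaging joins them, and produces a knot isotopic to the $i$th component of $L$. Therefore
\begin{equation}\label{eq.closed}
\Psi_\theta(x)=\kappa_\lambda\prod_i\theta_i(\id)\;J_x(\lambda),
\end{equation}
where $\kappa_\lambda\ne0$ is a product of inverse quantum dimensions and twist eigenvalues.

Next consider $\Psi_\theta(m_i(a)y)$ for any $y\in\SS(X)$. The arc $m_i$ spans a disk that passes over the 2--handle, misses $y$, and meets $\ell_i$ once. We shrink $m_i$ along this disk until it is a small clasp around the first end of $\ell_i$. The positive and the negative clasp differ by a crossing of the two ends of $m_i$, which can be absorbed into the state. So we may take the clasp to be the double braiding of the self-dual module $V_{2\rho}$ with $W_i$. Absorbing it gives
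\begin{equation}\label{eq.absorb}
\Psi_\theta(m_i(a)y)=\Psi_{\theta'}(y),\qquad\theta_i'(A)=\theta_i(u_aA),
\end{equation}
with the other $\theta_j$ unchanged. Here $u_a$ is a clasp operator that does not depend on $\lambda$, and every clasp operator arises from some state $a$.

For each $i$, replace the clasp operators in the products of Lemma~\ref{lem.clasp} by the corresponding stated arcs $m_i(a)$. Let $Z_k$ consist of all products of $n$ such elements, one for each $i$. By \eqref{eq.closed} and \eqref{eq.absorb},
$$
\Psi_\theta(\zeta x)=\kappa_\lambda\,(\theta_1\otimes\dots\otimes\theta_n)(u_\zeta)\,J_x(\lambda),
$$
where $u_\zeta\in\bigotimes_i\End(W_i)$ is the corresponding tensor product of operators. If $\lambda\in(\Lambda_+\cap\Omega_k)^n$, the highest weights of the $W_i$ lie in $\Omega_k$, so the $u_\zeta$ are linearly independent.

Suppose that $\sum c_{\zeta,j}\,\zeta x_j=0$. Applying $\Psi_\theta$ for all $\theta$ gives $\sum_jc_{\zeta,j}J_{x_j}(\lambda)=0$ for every $\zeta$ and every dominant $\lambda\in\Omega_k^n$. By the sign rule this holds on all of $\Omega_k^n$. Hence all $c_{\zeta,j}$ vanish.
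\end{proof}

\subsection{Proof of Theorems~\ref{thm.1} and~\ref{thm.2}(a)}

Let $N$ be the dimension of $(\B_{Ck}J_L)|_{\Omega_k^n}$, with $C$ as in Lemma~\ref{lem.walls}. By Lemma~\ref{lem.peripheral}, this space has a basis $J_{x_1},\dots,J_{x_N}$ in which each $x_j$ consists of meridians and longitudes colored in $R_{Ck}$. These curves and the arcs $m_i$ are short. So Proposition~\ref{prop.growth}(c) puts all the elements $\zeta x_j$, $\zeta\in Z_k$, in $F_{C'k}$. They are independent by Proposition~\ref{prop.open}. Thus Proposition~\ref{prop.growth}(a) gives
$$
N\,(C^{-1}k^{d-r})^n\le C^t(C'k)^{dn}.
$$
Since $n\le t$, Lemma~\ref{lem.walls} now yields $\dim\T_kJ_L\le C^tk^{rn}$, with a new constant $C$. This proves Theorem~\ref{thm.1}.

Finally, let $g_1,\dots,g_e\in\T_{k_0}J_L$ be independent over $\kk[Q^{\pm1}]$. The functions $Q^\mu g_j$ with all $|\mu_i|\le k$ are independent over $\kk$ and lie in $\T_{k+k_0}J_L$. There are at least $e\,(k^r/C')^n$ of them. Letting $k\to\infty$ gives $e\le C'^{\,n}C^t$, which bounds the rank. \qed

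\section{Complexity}\label{sec.complexity}

\subsection{Proof of Theorem~\ref{thm.2}(b)}

A change of framing multiplies $J_L$ by powers of $v^{(\lambda_i,\lambda_i+2\rho)}$. Conjugation by this function fixes the $Q$'s and multiplies each $E^\nu$ by a monomial in the $Q$'s, so the rank does not change. We may therefore use the blackboard framing. By part (a), it is enough to show that $(S^3,L)$ has size $O(c)$.

A regular neighborhood of the projection of $L$ is a union of $c$ balls, one around each crossing, glued along disks. Remove a tube around $L$, and triangulate each resulting block in one of finitely many fixed ways. These can be chosen to match along the gluing disks, and so that the meridians, the blackboard longitudes and the boundaries of the regions of the diagram are edge paths. The regions are disks, because the diagram is connected, and they cut the rest of $S^3$ into two balls. Triangulate the regions, and then the two balls, by coning. This uses $O(c)$ tetrahedra, and two barycentric subdivisions make the triangulation simplicial. \qed

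\subsection{Proof of Theorem~\ref{thm.2}(c) for links}

Let $L$ be the $0$--framed open chain of $n\geq2$ unknots with positive clasps. It has a connected diagram with $c=2(n-1)$ crossings. Removing the components one at a time, using Fact 0 and Weyl's character formula, gives
$$
H(0,0)\prod_{i=2}^{n-1}H(\lambda_i,0)\cdot J_L(\lambda)=\prod_{i=1}^{n-1}H(\lambda_i,\lambda_{i+1})
$$
in the notation of \eqref{eq.hopf}. The function $q^{-(\rho,\lambda_i+\rho)}H(\lambda_i,0)$ is a Laurent polynomial in the $Q$'s. So $\T J_L$ contains a linear combination, with nonzero coefficients, of functions $g_w=q^{\phi_w(\lambda)}$ indexed by $w\in W^{n-1}$. Here $\phi_w$ is a polynomial of degree two with quadratic part $\sum_i(\lambda_i,w_i\lambda_{i+1})$.

Up to a constant, $E^\nu g_w=Q^{B_w\nu}g_w$, and the linear maps $B_w$ are pairwise distinct. Each $g_w$ vanishes nowhere. Hence, after localization, it spans a line over $\kk(Q)$, which is a simple module over $\kk(Q)\otimes_{\kk[Q^{\pm1}]}\T$.

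No two of these modules are isomorphic. An isomorphism would give a rational function $p(Q)\neq0$ and some $\nu$ such that $E^\nu pE^{-\nu}/p$ is a nonconstant monomial. But this ratio is a quotient of two Laurent polynomials with the same Newton polytope. Our linear combination therefore generates the direct sum of all the lines, and $\rk J_L\ge|W|^{n-1}=|W|^{c/2}$. \qed

\subsection{Proof of Theorem~\ref{thm.2}(c) for knots}

Let $G=SL_2$, and let $K$ be a hyperbolic two-bridge knot whose determinant $p$ is prime. We combine the following published results.
\begin{itemize}
\item The characters of the nonabelian representations of the group of $K$ form the zero set of the Riley polynomial. For a generic trace of the meridian, it has degree $(p-1)/2$ in its other variable \cite{Ri}. Since $p$ is prime, it is irreducible over $\BQ$ \cite[Section A.1]{LT}.
\item Consequently, restriction to the boundary torus is injective on this curve outside a finite set \cite[Theorems 1.2 and 1.6]{LZ}.
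\item The AJ conjecture holds for $K$: at $q=1$, the minimal recursion of $J_K$ equals the $A$--polynomial, up to a factor in the meridian variable \cite[Corollary 1.9]{LZ}.
\end{itemize}
By the first two results, a generic eigenvalue of the meridian occurs with at least $(p-1)/2$ distinct eigenvalues of the longitude. By the third, $\rk J_K\ge(p-1)/2$.

Bourgain and Kontorovich \cite[Section 1.1]{BK} proved that there are infinitely many primes $p$ for which some reduced fraction $m/p\in(0,1)$ has all its partial quotients below an absolute constant. Such a continued fraction has length $O(\log p)$. So the two-bridge knot of $m/p$ has a diagram with $O(\log p)$ crossings. For large $p$ we have $m\not\equiv\pm1\pmod p$, so this knot is not a torus knot and is hyperbolic. Its rank is at least $(p-1)/2$, which is exponential in its crossing number. \qed

\section{The skein module of a 3--manifold is holonomic}\label{sec.bernstein}

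In this section $X$ has one gate on each boundary component, so every component of $\Sigma$ has one boundary circle.

\subsection{The boundary algebra}

Choose disjoint arcs $\eta_1,\dots,\eta_{2h}$, with ends on $\partial\Sigma$ away from the base points, that cut each component of $\Sigma$ into a disk. Choose arcs $\gamma_1,\dots,\gamma_{2h}$ at the base points such that $\gamma_i$ crosses $\eta_i$ once and misses the other $\eta_j$. The disks $\eta_i\times[0,1]$ define the filtration $\A_k=F_{(k,\dots,k)}(\Sigma\times[0,1])$. It is $U^{\otimes b}$--stable and satisfies $\A_k\A_l\subset\A_{k+l}$. The proof of Lemma~\ref{lem.handlebody} shows that $\A_k$ is the image of
$$
\Gamma\colon O_k^{\otimes2h}\to\A,\qquad\Gamma(a)=\gamma_{2h}(a_{2h})\cdots\gamma_1(a_1).
$$

Each $V_\lambda$ is a summand of a tensor product of $O(|\lambda|)$ modules from a fixed finite list. An arc colored by a tensor product differs from a product of arcs only by a braid at the gate, which can be absorbed. So $\A$ is finitely generated, and $\A_k$ is equivalent to a word length filtration up to linear rescaling of $k$. We may use it to compute Gelfand--Kirillov dimensions.

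\subsection{Bernstein's inequality}

\begin{proposition}\label{prop.bernstein}
There is $\varepsilon>0$, depending only on $G$ and $\Sigma$, with the following property. If $\N$ is an equivariant $\A$--module and $\N_0\subset\N$ is a nonzero finite-dimensional $U^{\otimes b}$--submodule, then $\dim\A_k\N_0\ge\varepsilon k^{dh}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
Put $\N_j=\A_j\N_0$ and $I_j=\{y\in\A:y\N_j=0\}$. Then $I_j$ is a left ideal, and $I_j\A_l\subset I_{j-l}$ for $l\le j$. It is also $U^{\otimes b}$--stable, because $\N_j$ is stable and the action is equivariant.

Fix $k$. Let $\Pi_i\colon\A\to\A$ add to a graph the boundary of the disk $\eta_i\times[0,1]$, colored by $P_{2k}$. We claim that there is $B$, depending only on $G$ and $\Sigma$, such that
\begin{equation}\label{eq.Pi}
\Pi_i(I_j)\subset I_{j-Bk}\qquad(j\ge Bk).
\end{equation}

It suffices to treat a curve colored by one module in $\CC_{Ck}$. The curve consists of a top arc, a bottom arc, and two vertical segments near $\partial\Sigma\times[0,1]$. Slide the segments along $\partial\Sigma$ until they run beside the gate. Let $y$ be a stated graph, lying at middle heights, and let $V$ be the tensor product of its modules at this gate. In a box around the gate we now see a morphism
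$$
\varphi_V\colon T\otimes V\otimes T'\to V,
$$
natural in $V$, where $T$ and $T'$ are the modules at the ends of the bottom and top arcs. Absorb $\varphi_V$ and expand it in bases of $T$ and $T'$. This writes the result as
$$
\sum_{\sigma,\tau}y'_\tau\;\varphi^{\sigma\tau}(y)\;y_\sigma.
$$
Here $y_\sigma$ and $y'_\tau$ are stated arcs that lie in $\A_{Bk}$, and $\varphi^{\sigma\tau}$ composes the state of $y$ with a linear endomorphism of $V$ that is natural in $V$. In the decomposition of Fact 1, the map $\varphi^{\sigma\tau}$ acts only on the simple factors $V^*$. So it preserves every $U^{\otimes b}$--submodule of $\A$, and in particular $I_j$. This proves \eqref{eq.Pi}.

For $a,a'\in O_k^{\otimes2h}$ put $\bar\Gamma(a')=\bar\gamma_1(a_1')\cdots\bar\gamma_{2h}(a_{2h}')$. In $\bar\Gamma(a')\Gamma(a)$, the disk $\eta_i\times[0,1]$ is crossed only by $\gamma_i$ and $\bar\gamma_i$. Apply Lemma~\ref{lem.cut}(a) to all these disks, and then Lemma~\ref{lem.cut}(b) for $i=2h,\dots,1$. We obtain
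$$
\Pi_1\cdots\Pi_{2h}\big(\bar\Gamma(a')\Gamma(a)\big)=\la a',a\ra\cdot1,
$$
where the pairing on $O_k^{\otimes2h}$ is perfect.

If $\Gamma(a)\in I_{2hBk}$, then \eqref{eq.Pi} shows that $\la a',a\ra\cdot1\in I_0$ for all $a'$. Since $\N_0\ne0$, this forces $a=0$. So $O_k^{\otimes2h}$ embeds in $\Hom(\N_{2hBk},\N_{(2hB+1)k})$. It follows that $\dim\N_{(2hB+1)k}\ge(\dim O_k)^h$, and \eqref{eq.Ok} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.3}}

Part (a) is Proposition~\ref{prop.bernstein}.

For (b), take the filtration $F_k$ of Proposition~\ref{prop.growth}. Since $\A_l=\Gamma(O_l^{\otimes2h})$, there is $B$ with $\A_lF_k\subset F_{k+Bl}$. Consider a strictly increasing chain of equivariant submodules of $\SS(X)$ with $e$ successive quotients, and give these quotients the induced filtrations. For some $k_0$, each of them is nonzero in degree $k_0$. By Proposition~\ref{prop.bernstein}, each has dimension at least $\varepsilon l^{dh}$ in degree $k_0+Bl$. Hence
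$$
e\,\varepsilon\,l^{dh}\le\dim F_{k_0+Bl}\le C^t(k_0+Bl)^{dh}.
$$
Letting $l\to\infty$ gives $e\le C^tB^{dh}/\varepsilon$. So $\SS(X)$ has finite length as an equivariant module. It is therefore generated over $\A$ by a finite-dimensional $U^{\otimes b}$--submodule. Its Gelfand--Kirillov dimension is at most $dh$ by Proposition~\ref{prop.growth}(a), and at least $dh$ by part (a) if it is nonzero.

For (c), let $P\subset\Sk(X)$ be a submodule over the skein algebra of $\partial X$. The invariant part of $\A$ is spanned by closed graphs, so it preserves $P$. For $y\in\A$ and $x\in P$ we have $\av(yx)=\av(y)x$, because $x$ is invariant. Thus $P$ is the invariant part of the equivariant submodule $\A P\subset\SS(X)$. The map $P\mapsto\A P$ therefore preserves strict inclusions, and $\Sk(X)$ has finite length. If $X$ is closed, then $h=0$ and $\SS(X)=\Sk(X)$, and Proposition~\ref{prop.growth}(a) gives $\dim\Sk(X)\le C^t$. \qed

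\end{document}
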